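# Relaxing and removing the Taylor sign condition for an incompressible liquid with free boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lindblad proved that the linearized free boundary Euler equations are well posed when the Taylor coefficient $a$ is strictly positive. We prove three results without that hypothesis, in every dimension and with vorticity. First, well-posedness in $C^\infty$ survives when $a\ge0$ and $a$ oscillates boundedly many times. Second, with no sign condition, the linearized and the nonlinear problems are well posed in tangential Gevrey classes of index at most 2. Third, if $a$ is negative at a single point of any smooth initial state, there are arbitrarily small smooth perturbations for which the nonlinear problem has no solution. The index 2 is optimal.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded domain with smooth boundary $\Gamma$ and outer normal $N$. Repeated indices are summed. In Lagrangian coordinates the free boundary Euler equations are
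$$x_{tt}\cdot\partial_bx+\partial_bp=0,\quad \det\nabla x=1,\quad p|_\Gamma=0,\qquad x(0)=\mathrm{id},\quad x_t(0)=v_0, \tag{E}$$
with $\operatorname{div}v_0=0$. A *classical solution* has $x,x_t,p\in C([0,T];C^{1,\gamma}(\overline\Omega))$ for some $T,\gamma>0$, and each $x(t)$ is an embedding. By Sobolev embedding, solutions with velocity and surface in $H^\sigma$, $\sigma>n/2+1$, give classical solutions.

The *Taylor coefficient* is $a=-\partial_Np$ on $[0,T]\times\Gamma$. It is a positive multiple of its Eulerian counterpart. Its initial value $a_0$ is determined by the data, since $-\Delta p(0)=\operatorname{tr}(\nabla v_0)^2$.

The linearized equations for $(\xi,\pi)=(\delta x,\delta p)$ are
$$\xi_{tt}\cdot\partial_bx+x_{tt}\cdot\partial_b\xi+\partial_b\pi=0,\quad \operatorname{div}W=0,\quad \pi|_\Gamma=0,\qquad W=(\nabla x)^{-1}\xi. \tag{L}$$
Data for (L) are always assumed to satisfy $\operatorname{div}W=\operatorname{div}W_t=0$. Put
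$$E_r=\|W_t\|_{H^r(\Omega)}+\|W\|_{H^r(\Omega)}+\|W\cdot N\|_{H^r(\Gamma)} .$$

### Previous results

Let $\overline\Omega$ be diffeomorphic to a ball and let $(x,p)$ be a smooth solution with $a\ge c_0>0$. Lindblad [L1, Theorem 1.1] proved that (L) has a smooth solution for all smooth data, and that $E_r(t)\le C_rE_r(0)$ for $r\ge0$. Under the same sign condition, (E) was solved in [L2, CS]. The optimal Sobolev range $\sigma>n/2+1$ was reached in [WZZZ], and with continuous dependence by Ifrim, Pineau, Tataru and Taylor [IPTT].

Without the strict sign condition, the best results known to us are the following.

* Wu [W] allows $a$ to vanish at the crests of two-dimensional irrotational waves.
* Irrotational analytic theory needs no sign condition [KN]. Su [S] proved Gevrey-2 well-posedness for two-dimensional water waves with point vortices, and expected this index to be sharp.
* Ebin [Eb] proved discontinuous dependence at the rigidly rotating disc, and Hao [H] treated the rotating cylinder. Ill-posedness whenever $a\ge0$ fails is described in [IPTT, §1] as widely believed but not proved in full generality. This is recalled in [H].

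### New results

We first replace $a\ge c_0$ by a weaker condition.

**(H)** $a\ge0$, and there are $K\ge0$ and an integer $\nu\ge1$ such that, for each $y\in\Gamma$, $[0,T]$ is a union of at most $\nu$ intervals on each of which $t\mapsto e^{-Kt}a(t,y)$ is monotone.

Lindblad's condition implies (H), with $\nu=1$ and $K$ large. If $\Gamma$ and $a$ are real analytic, (H) is equivalent to $a\ge0$. Indeed, the fibres of the compact subanalytic set $\{a_t=0\}$ over $\Gamma$ have boundedly many components [BM, Theorem 3.14]. The shear flow $x=y+ty_2e_1$, $p=0$, is a simple degenerate example.

**Theorem 1 (degenerate sign).** Let $\overline\Omega$ be diffeomorphic to a ball and let $(x,p)$ be a smooth solution on $[0,T]$ satisfying (H). For all smooth data, (L) has a unique smooth solution on $[0,T]$, and
$$E_r(t)\le C_rE_{r+\nu}(0),\qquad r\ge1 .$$

Next let $1<s\le2$, and let $\Gamma$ be connected and of Gevrey class $G^s$. Fix $\gamma\in(0,1)$ and finitely many vector fields $Z_j\in G^s(\overline\Omega)$ that are tangent to $\Gamma$ and span its tangent spaces. They may vanish outside an arbitrarily thin collar. Write $Z^I=Z_{i_1}\cdots Z_{i_k}$ and $|I|=k$. Let $\mathcal G^s$ consist of the functions $u$ such that, for some $A$ and all $I$,
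$$\|Z^Iu\|_{C^{1,\gamma}(\overline\Omega)}\le A^{|I|+1}|I|!^s .$$
This class contains $G^s(\overline\Omega)$, but asks for only $C^{1,\gamma}$ regularity in the normal direction and off the collar. A function of time is *of class $\mathcal G^s$* if it lies in $C^2([0,T];C^{1,\gamma})$, and it and its first two time derivatives satisfy these bounds with $A$ independent of $t$.

**Theorem 2 (no sign condition).** In this setting:

(a) For every divergence free $v_0\in\mathcal G^s$, (E) has a solution with $x$ of class $\mathcal G^s$ on some interval $[0,T]$. It is unique in this class and depends Lipschitz continuously on $v_0$ in the norms of §3.

(b) About any solution of class $\mathcal G^s$ on $[0,T]$, problem (L) with $\xi(0),\xi_t(0)\in\mathcal G^s$ has a unique solution with $\xi$ of class $\mathcal G^s$. It exists on all of $[0,T]$ if $s<2$, and on some $[0,T']$ if $s=2$.

**Theorem 3 (necessity).** Let $v_0\in C^\infty(\overline\Omega)$ be divergence free, with $a_0(y_0)<0$ at some $y_0\in\Gamma$. There is a harmonic $h\in C^\infty(\overline\Omega)$ such that:

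(a) For all sufficiently small $\varepsilon\ne0$, (E) with initial velocity $v_0+\varepsilon\nabla h$ has no classical solution on any time interval.

(b) If $v_0$ itself has a smooth solution, then (L) with $\xi(0)=0$, $\xi_t(0)=\nabla h$ has no $C^3$ solution on any time interval.

If $\Gamma$ and $v_0$ are of class $G^2$, one can take $h\in G^s(\overline\Omega)$ for every $s>2$.

This proves the general ill-posedness statement raised in [IPTT], in the strong form of nonexistence. It also shows that both parts of Theorem 2 fail for every $s>2$.

**Corollary 4.** In (a) and (b), let $\overline\Omega$ be diffeomorphic to a ball and let $(x,p)$ be a smooth solution on $[0,T]$.

(a) The conclusion of Lindblad's theorem holds on some $[0,T']$ if and only if $\min a_0>0$.

(b) Let $\Gamma$ and $a$ be real analytic. Then (L) has a smooth solution on $[t_0,T]$ for every $t_0<T$ and all smooth data at $t_0$ if and only if $a\ge0$.

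(c) Let $\Gamma$ be connected and $G^2$. Let $v_0\in C^{1,\gamma}(\overline\Omega)$ be divergence free, with $\operatorname{curl}v_0\in G^2(\overline\Omega)$ and $a_0<0$ on $\Gamma$. Then (E) has a classical solution if and only if $v_0\in G^2(\overline\Omega)$.

Part (c) applies near Ebin's rotating disc. We do not treat the nonlinear Sobolev problem when $\min a=0$. Nor do we know whether the oscillation bound in (H) can be dropped; for the model $u_{tt}=a(t)u_{yy}$, the condition $a\ge0$ alone is insufficient [CoS].

The weights in §2 adapt the approximate energies of [CJS]. Anisotropic Gevrey classes for Lagrangian flows appear in [CKV]. The principle behind Theorem 3, that an unstable interface must be regular, was used for two-dimensional two-fluid problems in [KL].

### Preliminaries

Let $\mathsf C^b_i$ be the cofactor of $\partial_bx^i$, so that $\partial_b\mathsf C^b_i=0$. For classical solutions, in the sense of distributions,
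$$\omega_{bc}:=\partial_bx_t\cdot\partial_cx-\partial_cx_t\cdot\partial_bx\ \text{ is independent of }t,\qquad \partial_b(\mathsf C^b_ix^i_{tt})=-\partial_t\mathsf C^b_i\,\partial_bx^i_t. \tag{1.1}$$
The first identity is the curl of $\partial_t(x_t\cdot\partial_bx)=\partial_b(|x_t|^2/2-p)$. The second is the time derivative of $\partial_b(\mathsf C^b_ix^i_t)=\partial_t\det\nabla x=0$.

If a positive sequence satisfies $\binom{k+l}{k}M_kM_l\le M_{k+l}$, then
$$\sum_{k_1+\dots+k_j=k}\frac{k!}{k_1!\cdots k_j!}\prod_i\frac{M_{k_i}}{(k_i+1)^2}\le C_j\frac{M_k}{(k+1)^2}, \tag{1.2}$$
because some $k_i\ge k/j$ and $\sum(k+1)^{-2}<\infty$.

## 2. Proof of Theorem 1

We use the standard calculus of $\Psi^m=\Psi^m_{1,0}(\Gamma)$; see [Ta]. All bounds below are uniform in time.

### 2.1 An equation on the boundary

Put $g_{bc}=\partial_bx\cdot\partial_cx$, $w=W\cdot N$ and $\Phi=W\cdot\nabla p-\pi$. Insert $\xi=W^c\partial_cx$ in (L). The matrix $\partial_bx_{tt}\cdot\partial_cx$ is symmetric, and $2\partial_bx\cdot\partial_cx_t=(g_t-\omega)_{bc}$. Hence (L) is equivalent to
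$$\partial_t(gW_t-\omega W)=\nabla\Phi,\qquad \operatorname{div}W=0,\qquad \Phi|_\Gamma=-aw. \tag{2.1}$$
This is [L1, (2.19)]. We estimate smooth solutions of (2.1), for any smooth coefficient $a$ satisfying (H).

Let $\Delta_g=\operatorname{div}g^{-1}\nabla$, and let $\Delta_g^{-1}$ be its inverse with zero Dirichlet data. Let $\Lambda$ send $\phi|_\Gamma$ to $N\cdot g^{-1}\nabla\phi$ when $\Delta_g\phi=0$. Then $\Lambda$ is a nonnegative self-adjoint classical elliptic operator of order 1, smooth in $t$.

We have $W_{tt}=g^{-1}\nabla\Phi+BW_t$ with $B=g^{-1}(\omega-g_t)$. Taking the divergence determines $\Phi$. Taking the normal trace then gives
$$w_{tt}+\Lambda(aw)=T_1W_t,\qquad T_1Y=N\cdot(BY-g^{-1}\nabla\Delta_g^{-1}\operatorname{div}BY)|_\Gamma .$$

Integrating (2.1) gives $W_t=g^{-1}(\omega W+z_0+\nabla\phi)$, where $z_0=(gW_t-\omega W)(0)$ and $\int_\Omega\phi=0$. The conditions $\operatorname{div}W_t=0$ and $N\cdot W_t=w_t$ determine $\phi$, through the invertible elliptic problem $\phi\mapsto(\Delta_g\phi-\int_\Omega\phi,\ N\cdot g^{-1}\nabla\phi)$. Thus
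$$W_t=T_2w_t+T_3(\omega W+z_0). \tag{2.2}$$
For every real $r\ge1$, the operators $T_i$ are bounded when interior functions are measured in $H^r$ and boundary functions in $H^{r-1/2}$.

Let $S(t,t')$ be the propagator generated by the bounded operators $T_3\omega$. Solving (2.2) for $W$ gives
$$w_{tt}+\Lambda(aw)=\mathcal Kw_t+f,\qquad \mathcal Ku(t)=K_0(t)u(t)+\int_0^tK_1(t,t')u(t')\,dt'. \tag{2.3}$$
Here $K_0=T_1T_2$, $K_1=T_1T_3\omega\,S(t,t')T_2(t')$, and $\|f\|_{H^{r-1/2}}\le CE_r(0)$.

**Lemma 5.** $K_0$ and $K_1$ are bounded families in $\Psi^0$.

*Proof.* Call an operator between the above Sobolev scales *regular* if the following holds for all $r\ge1$. Each iterated commutator with $l$ smooth functions and any number of smooth vector fields tangent to $\Gamma$ has the same mapping property, with a gain of $l$ derivatives.

Differential operators, traces and $\phi\mapsto\int_\Omega\phi$ are regular, and so are compositions of regular operators. The identities
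$$[T^{-1},D]=-T^{-1}[T,D]T^{-1},\qquad [S(t,t'),D]=\int_{t'}^tS(t,\tau)[T_3\omega,D]S(\tau,t')\,d\tau$$
show by induction that $S$ and the inverses of the two elliptic problems are regular. Hence $K_0$ and $K_1$ are regular.

On a closed manifold these commutator bounds characterize $\Psi^0$. This is the criterion of Beals, Dunau and Coifman–Meyer; see [Tu]. By the open mapping theorem they also control its seminorms. ∎

### 2.2 Weights

Let $1=\sum_{j\ge0}P_j$ be a Littlewood–Paley decomposition for the Laplacian of $\Gamma$. Let $\tilde P_j$ be slightly wider multipliers with $\tilde P_jP_j=P_j$.

Say that a sequence of operators $R_j$ has *order $m$* if $2^{j\sigma}R_j$ is bounded in $\Psi^{m+\sigma}$ for every real $\sigma$. The sequences $P_j$ and $\tilde P_j$ have order 0. Composition with an element of $\Psi^{m'}$ adds $m'$ to the order, and commutation adds $m'-1$.

Call positive functions $\mu_j$ on $\Gamma$ *tempered* if $\mu_j(y)\le C2^{C|j-k|}(1+2^j|y-z|)^C\mu_k(z)$.

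**Lemma 6.** If $R_j$ has order $m$, its kernel satisfies, for every $L$,
$$|R_j(y,z)|\le C_L2^{jm}2^{j(n-1)}(1+2^j|y-z|)^{-L}. \tag{2.4}$$
If $\mu_j$ is tempered, then $\sum_j\|\mu_jR_ju\|_{L^2}^2\le C\sum_j\|2^{jm}\mu_jP_ju\|_{L^2}^2$.

*Proof.* In a chart, the symbol of $R_j$ satisfies $|\partial_\theta^\alpha r_j(y,\theta)|\le C_\alpha2^{j(m-|\alpha|)}(1+2^{-j}|\theta|)^{-n}$. The smoothing remainder is $O(2^{-jL})$ for all $L$. Integration by parts gives (2.4).

For any choice of $k=k(j)$, the sequence $2^{L|j-k|}R_j\tilde P_k$ has order $m$, with uniform bounds, so it also satisfies (2.4). Write $R_ju=\sum_kR_j\tilde P_kP_ku$ and apply Schur's test. ∎

Define
$$b_j=a+2^{-j}e^{Kt},\qquad \ell_j=\log(e^{-Kt}b_j),\qquad V_j=\int_0^t|\partial_t\ell_j|\,dt',\qquad m_j=e^{-V_j/2}.$$
Then
$$\partial_tm_j\le0,\qquad \partial_t(m_j^2b_j)\le Km_j^2b_j,\qquad 2^{-j}\le b_j\le C. \tag{2.5}$$
Since $a\ge0$ on the closed manifold $\Gamma$, Glaeser's inequality gives $|\nabla_\Gamma a|^2\le Ca$. So $\sqrt{b_j}$ is uniformly Lipschitz in $y$, and
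$$|\ell_j(t,y)-\ell_k(t,z)|\le2\log(1+C2^{j/2}|y-z|)+|j-k|\log2 .$$
By (H),
$$V_j(t,y)=\max_{0\le t_0\le\dots\le t_\nu\le t}\ \sum_{i=1}^\nu|\ell_j(t_i,y)-\ell_j(t_{i-1},y)| .$$
Consequently
$$c\,2^{-j\nu/2}\le m_j\le1,\qquad \frac{m_j(t,y)}{m_k(t,z)}\le2^{\nu|j-k|}(1+C2^{j/2}|y-z|)^{2\nu}. \tag{2.6}$$
In particular, $2^{j\sigma}m_j$ and $2^{j\sigma}m_j\sqrt{b_j}$ are tempered for each $\sigma$.

### 2.3 The energy estimate

Let $\Theta=(1+\Lambda)^{1/2}\in\Psi^{1/2}$, and put $u=w_t$ and $\zeta=\Theta w$. Then $\zeta_t=\Theta u+\Theta_t\Theta^{-1}\zeta$, and $\Lambda a\Theta^{-1}-\Theta a\in\Psi^{-1/2}$.

Put $u_j=P_ju$, $\zeta_j=P_j\zeta$ and $\Theta_j=\tilde P_j\Theta\tilde P_j$. Equation (2.3) gives
$$\begin{aligned}\partial_tu_j&=-\Theta_j(b_j\zeta_j)+R_j\zeta+P_j(\mathcal Ku+f),\\ \partial_t\zeta_j&=\Theta_ju_j+R_j'u+R_j''\zeta .\end{aligned}$$
Here $R_j=\Theta_jb_jP_j-P_j\Lambda a\Theta^{-1}$ has order $-1/2$, and $R'_j,R''_j$ have order 0. Consider
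$$\mathcal E=\sum_j2^{2j\sigma}\int_\Gamma m_j^2(u_j^2+b_j\zeta_j^2)\,dS .$$
We estimate the terms of $\mathcal E'$ in turn.

By (2.5), differentiating the weights contributes at most $K\mathcal E$. By Lemma 6 and $2^{-j/2}\le\sqrt{b_j}\le C$, the terms containing $R_j,R_j',R_j''$ and $K_0$ contribute at most $C\mathcal E$. Since $m_j(t)\le m_j(t')$ for $t'\le t$, the term containing $K_1$ contributes at most $C\mathcal E^{1/2}\int_0^t\mathcal E^{1/2}$.

As $\Theta_j$ is self-adjoint, the two leading terms add up to
$$2\sum_j2^{2j\sigma}\big\langle[m_j^2,\Theta_j]u_j,\ b_j\zeta_j\big\rangle .$$
The kernel of $m_j^{-1}[m_j^2,\Theta_j]m_j^{-1}$ is $\big(\frac{m_j(y)}{m_j(z)}-\frac{m_j(z)}{m_j(y)}\big)\Theta_j(y,z)$. By (2.6), the first factor is at most $C2^{j/2}|y-z|(1+2^j|y-z|)^{2\nu}$ in modulus. The second satisfies (2.4) with $m=1/2$. By Schur's test these operators are uniformly bounded on $L^2$, so the leading terms also contribute at most $C\mathcal E$.

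Therefore $\mathcal E'\le C\mathcal E+C\int_0^t\mathcal E+C\|f\|_{H^\sigma}^2$. Gronwall's inequality and (2.6) give
$$\|w_t(t)\|_{H^{\sigma-\nu/2}}\le C\mathcal E(t)^{1/2}\le CE_{\sigma+1/2}(0).$$
Take $\sigma=r+\nu/2$. This bounds $w_t$ and $w$ in $H^r(\Gamma)$, and (2.2) then bounds $W$ and $W_t$ in $H^r(\Omega)$. Since $(\nu+1)/2\le\nu$, we obtain $E_r(t)\le C_rE_{r+\nu}(0)$. Uniqueness follows.

### 2.4 Existence

Lindblad's Theorem 2.1 in [L1] gives smooth solutions of (2.1) for smooth data whenever $a=-\partial_N\tilde p>0$, where $\tilde p$ is smooth and vanishes on $\Gamma$. It does not require $\tilde p$ to be the pressure of $x$. The reduction to the unit ball is explained in [L1, §2].

Choose a smooth $d$ with $d=0$ and $\partial_Nd=-1$ on $\Gamma$. Take $\tilde p=p+\varepsilon e^{Kt}d$. The coefficients $a+\varepsilon e^{Kt}$ satisfy (H) with the same $K$ and $\nu$, so §2.3 bounds the solutions in every $H^r$, uniformly for $0<\varepsilon\le1$. The equation then bounds all time derivatives. As $\varepsilon\to0$, a subsequence converges in $C^\infty$ to a solution of (2.1). This proves Theorem 1. ∎

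### 2.5 The estimate without loss fails at a zero of $a$

**Proposition 7.** Let $(x,p)$ be a smooth solution with $a_0(y_0)=0$. There are no $T',C>0$ such that all smooth data have a smooth solution of (L) on $[0,T']$ with $E_0(t)\le CE_0(0)$.

*Proof.* Suppose there are. For small $\ell>0$, take the fundamental solution of $\Delta$ with pole $y_0+\ell N(y_0)$. Differentiate it twice in the direction $N(y_0)$, and normalize the result $h$ by $\|\nabla h\|_{L^2(\Omega)}=1$. Then $|\nabla^jh|\le C\ell^{n/2+1}(\ell+|y-y_0|)^{-n-j}$ on $\overline\Omega$ for $j=0,1$. Since $|a|\le C(t+|y-y_0|)$,
$$\|h\|_{L^2(\Gamma)}\le C\ell^{1/2},\qquad \|a\,\partial_Nh\|_{L^2(\Gamma)}\le C(t\ell^{-1/2}+\ell^{1/2}).$$

Solve with $W(0)=0$ and $W_t(0)=\nabla h$. By (2.1), $m(t)=\int_\Omega(gW_t-\omega W)\cdot\nabla h$ satisfies $m(0)=1$ and $m'=-\int_\Gamma aw\,\partial_Nh$. So $m=1+O(\ell^{1/6})$ for $t\le\ell^{1/3}$. Also $\int_\Omega W_t\cdot\nabla h=m+O(t)$. At $t=\ell^{1/3}$ we get
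$$\tfrac12\ell^{1/3}\le\int_\Omega W\cdot\nabla h=\int_\Gamma wh\le C\ell^{1/2},$$
which is false for small $\ell$. ∎

## 3. Proof of Theorem 2

We write (E) as $x_{tt}=F(x,x_t)$, where $F$ loses one tangential derivative of $x$ and none of $x_t$.

### 3.1 The acceleration

Let $X=C^{1,\gamma}(\overline\Omega;\mathbb R^n)$ and $Y=\{x\in X:x|_\Gamma\in C^{2,\gamma}\}$. Then
$$\|x\|_Y\le C(\|x\|_X+\max_j\|Z_jx\|_X). \tag{3.1}$$
Let $\iota:\Gamma\to\overline\Omega$ be the inclusion, and put $\mathrm{vol}(x)=dx^1\wedge\dots\wedge dx^n$. For $x\in Y$ and $G,v\in X$, define triples of differential forms
$$L_xG=\big(\partial_\tau\mathrm{vol}(x+\tau G)|_{\tau=0},\ dG^i\wedge dx^i,\ \iota^*(G^idx^i)\big),$$
$$H(x,v)=\big(-\partial_\tau^2\mathrm{vol}(x+\tau v)|_{\tau=0},\ 0,\ 0\big).$$
They lie in $\mathcal F=C^\gamma(\overline\Omega)\times C^\gamma(\overline\Omega)\times C^{1,\gamma}(\Gamma)$. Their components are bounded multilinear expressions. The $Z_j$ act on them as Lie derivatives, by the Leibniz rule.

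**Lemma 8.** If $x\in Y$ is an embedding, then $\|G\|_X\le C\|L_xG\|_{\mathcal F}$. The constant is locally uniform in $x\in Y$.

*Proof.* Transport $G$ to the $C^{2,\gamma}$ domain $\mathcal D=x(\Omega)$. The components of $L_xG$ become the divergence, the curl and the tangential trace of $G$.

For a $C^{1,\gamma}$ field $\tau$ tangent to $\partial\mathcal D$,
$$\Delta(\tau\cdot G)=\partial_j\big[G^i\partial_j\tau^i+\tau^i(\partial_jG^i-\partial_iG^j)+\tau^j\operatorname{div}G\big]+\partial_j\tau^i\partial_iG^j-\operatorname{div}\tau\operatorname{div}G .$$
The Schauder estimate [GT, Theorem 8.33] bounds $\|\tau\cdot G\|_{C^{1,\gamma}}$ by $C(\|L_xG\|_{\mathcal F}+\|G\|_{C^1})$. Near the boundary, the gradient of the normal component is determined algebraically by $G$, its divergence and curl, and the gradients of its tangential components. Together with interior estimates, this gives $\|G\|_X\le C(\|L_xG\|_{\mathcal F}+\|G\|_{C^1})$.

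By compactness, the last term can be dropped if $L_x$ is injective. If $L_xG=0$, the extension of $G$ by zero is curl free on $\mathbb R^n$, so $G=\nabla\phi$. The function $\phi$ is harmonic in $\mathcal D$ and constant on the connected boundary. Hence $G=0$. Local uniformity follows from the norm continuity of $x\mapsto L_x$. ∎

For an embedding $x\in Y$ and $v\in X$, put $u=v\circ x^{-1}$. Let $P\in C^{2,\gamma}(\overline{\mathcal D})$ solve
$$-\Delta P=\operatorname{tr}(\nabla u)^2-(\operatorname{div}u)^2,\qquad P|_{\partial\mathcal D}=0 .$$
Then $F(x,v)=-(\nabla P)\circ x$ is the unique solution in $X$ of $L_xF=H(x,v)$.

Differences satisfy
$$L_x\big(F(\tilde x,\tilde v)-F(x,v)\big)=H(\tilde x,\tilde v)-H(x,v)-(L_{\tilde x}-L_x)F(\tilde x,\tilde v). \tag{3.2}$$
So $F:Y\times X\to X$ is locally Lipschitz. Since $L_x$ has closed range, (3.2) also shows that $F$ is $C^1$, with
$$L_x\big[F'(x,v)(\xi,\zeta)\big]=H'(x,v)(\xi,\zeta)-(L'_x\xi)F(x,v). \tag{3.3}$$

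For functions of class $\mathcal G^s$, (E) is equivalent to $x_{tt}=F(x,x_t)$. Indeed, (E) implies $L_xx_{tt}=H(x,x_t)$. Conversely, $x_{tt}=F$ gives the momentum equation with $p=P\circ x$. It also gives $\partial_t^2\det\nabla x=0$, so $\det\nabla x=1$ by the initial conditions.

In the same way, (L) is equivalent to $\xi_{tt}=F'(x,x_t)(\xi,\xi_t)$. Here $\pi$ is obtained by differentiating $F^idx^i$ with respect to $(x,v)$. This form takes values in $\{dq:q\in C^{1,\gamma},\ q|_\Gamma=0\}$, a closed subspace of the $C^\gamma$ one-forms.

### 3.2 Gevrey bounds

For $E\in\{X,Y,\mathcal F\}$ put
$$\|u\|_{E,A}=\sup_I\frac{(|I|+1)^2\|Z^Iu\|_E}{A^{|I|}|I|!^s}.$$
By (1.2), the multilinear expressions above are bounded in these norms, uniformly in $A$. By (3.1), every $u\in\mathcal G^s$ has $\|u\|_{Y,A}<\infty$ for large $A$.

**Lemma 9.** Let $x_*\in\mathcal G^s$ be an embedding and let $R>0$. There are $A_*,\varepsilon_*,C_*>0$ such that the following holds for all $A\ge A_*$. On the set $\|x-x_*\|_{Y,A}\le\varepsilon_*$, $\|v\|_{X,A}\le R$, we have $\|F\|_{X,A}\le C_*$. In these norms, the Lipschitz constant of $F$ and the norm of $F'$ are also at most $C_*$.

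The constants are uniform when $x_*$ ranges over a set of embeddings that is compact in $Y$ and has uniform $\mathcal G^s$ bounds.

*Proof.* By (3.2) and (3.3), it suffices to show that, for $G\in X$,
$$\|G\|_{X,A}\le C\|L_xG\|_{\mathcal F,A}.$$
Assume the right side is finite.

First we show by induction on $|I|$ that all $Z^IG$ belong to $X$. Suppose this holds up to length $|I|$. Let $G_1=Z^IG$ and $H_1=L_xG_1$. The Leibniz rule gives $Z_jH_1\in\mathcal F$. If $\phi_h$ is the flow of $Z_j$, then
$$L_x(G_1\circ\phi_h-G_1)=\phi_h^*H_1-H_1-(L_{x\circ\phi_h}-L_x)(G_1\circ\phi_h)=O(h)\quad\text{in }\mathcal F .$$
Lemma 8 and the Arzelà–Ascoli theorem give $Z_jG_1\in X$.

Next, every term of $L_xZ^IG-Z^IL_xG$ has at least one $Z_j$ on a factor $x$. Let $\|x\|'$ be defined as $\|x\|_{Y,A}$, but with the supremum restricted to $|I|\ge1$. Let $\|G\|^{(k)}$ be defined as $\|G\|_{X,A}$, restricted to $|I|\le k$. Lemma 8 and (1.2) give
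$$\|G\|^{(k)}\le C\|L_xG\|_{\mathcal F,A}+C\|x\|'\,\|G\|^{(k)} .$$
Now $\|x\|'\le\|x_*\|'+\varepsilon_*$, and $\|x_*\|'\to0$ as $A\to\infty$. So the last term can be absorbed. Let $k\to\infty$. ∎

### 3.3 Contraction

For $\lambda\ge1$ and $\mu\ge0$ put
$$|||f|||_E=\sup_{0\le t\le T}e^{-\mu t}\|f(t)\|_{E,Ae^{\lambda t}},\qquad Jf=\int_0^tf,\qquad \tau=\min(T,1/\mu).$$
We have $J^2e^{(\mu+\lambda k)t}\le(\mu+\lambda k)^{-2}e^{(\mu+\lambda k)t}$. Together with (3.1), this gives
$$|||Jf|||_X+|||J^2f|||_Y\le\kappa|||f|||_X,\qquad \kappa=C\Big(\tau+\tau^2+Ae^{\lambda T}\sup_{k\ge1}\frac{k^s}{(\mu+\lambda k)^2}\Big).$$
For fixed $A$, $\kappa\to0$ in each of two regimes:

1. $s\le2$, $\mu=0$, $T=1/\lambda$, and $\lambda\to\infty$;
2. $s<2$, $\lambda=1$, $T$ fixed, and $\mu\to\infty$.

For (a), apply Lemma 9 with $x_*=\mathrm{id}$, choosing $R$ and $A\ge A_*$ so that $\|v_0\|_{X,A}\le R-1$ and $\|v_0\|_{Y,A}<\infty$. In regime 1, the map
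$$f\mapsto F(\mathrm{id}+tv_0+J^2f,\ v_0+Jf)$$
is a contraction of the complete set $\{f\in C([0,T];X):|||f|||_X\le C_*\}$. Its fixed point is $x_{tt}$. It depends Lipschitz continuously on $v_0$, measured in $\|\cdot\|_{Y,A}$.

Any two solutions of class $\mathcal G^s$ lie in one such set after increasing $A$ and decreasing $T$. So they agree for a short time. Restarting with $x_*=x(t_0)$ gives uniqueness on their common interval.

For (b), apply Lemma 9 with $x_*=x(t)$. The affine map
$$f\mapsto F'(x,x_t)\big(\xi(0)+t\xi_t(0)+J^2f,\ \xi_t(0)+Jf\big)$$
has Lipschitz constant at most $C_*\kappa$. Use regime 2 if $s<2$, and regime 1 if $s=2$. Uniqueness follows as before. ∎

## 4. A negative Taylor coefficient forces regularity of the data

After a rigid motion, assume $y_0=0$ and $\Omega=\{y_n<\eta(y')\}$ near $0$, with $\eta(0)=0$ and $\nabla\eta(0)=0$. Relabel the particles by the volume preserving map $\psi(y)=(y',y_n+\eta(y'))$. The equations and (1.1) keep their form on $\{y_n<0\}$. Now $x(0)=\psi$, and $\omega$ is the pullback of $\operatorname{curl}v_0$.

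In this section $D^k$ denotes a derivative of order $k$ in $y'$. Norms of $D^ku$ are maximized over all such derivatives.

Call a sequence $M_k=k!^2\mu_k$ *admissible* if $\mu_0=1$, $\mu_k\ge1$ and $\mu_k\mu_l\le\mu_{k+l}$. It then satisfies (1.2). For $k\ge2$ it also satisfies $k^2M_{k-1}\le M_k$ and $k^4M_{k-2}\le4M_k$.

**Proposition 10.** Let $(x,p)$ be a classical solution with $a_0(0)<0$. Let $M_k$ be admissible, and suppose that on a fixed neighbourhood of $0$
$$\|D^k\eta\|_{C^2}+\|D^k\omega\|_{C^1}\le A^{k+1}M_k\qquad(k\ge0). \tag{4.1}$$
Then $|D^k(v_0\circ\psi)|\le B^{k+1}M_k$ near $0$, for some $B$ and all $k$.

Suppose also that $(x,p)$ is smooth and that (L) has a $C^3$ solution with $\xi(0)=0$, $\xi_t(0)=\nabla h$. Then $(\nabla h)\circ\psi$ satisfies bounds of the same form.

### 4.1 A linear estimate

For $1\le\rho\le2$ let $Q_\rho=[-\rho,\rho]^{n-1}\times[-\rho,0]$, and put
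$$|g|_{\alpha,\rho}=\sup_{0\le t\le\rho}\|g(t)\|_{C^\alpha(Q_\rho)} .$$
Let $[g]_\beta$ denote the Hölder seminorm in $y$, maximized over $t$.

Fix $\beta\in(0,1)$. Consider pairs $U=(u,q)$ with $u,\nabla u,u_t,u_{tt},q,\nabla q$ continuous, and the system
$$\begin{gathered}u(0)=f_0,\qquad \operatorname{div}u=f_1,\qquad \operatorname{curl}u=f_2,\qquad q|_{y_n=0}=0,\\ u_{tt}-\nabla u^n+\nabla q=f_3,\qquad \operatorname{div}u_{tt}=\operatorname{div}f_4+f_5 .\end{gathered} \tag{S}$$
Here $(\operatorname{curl}u)_{bc}=\partial_bu^c-\partial_cu^b$. The system is overdetermined, and we use it only for a priori estimates. Put
$$\|U\|_\rho=|U|_{1+\beta,\rho}+|u_{tt}|_{\beta,\rho},\qquad \langle f\rangle_\rho=\|f_0\|_{C^{1+\beta}(Q_\rho)}+\sum_{i=1}^4|f_i|_{\beta,\rho}+|f_5|_{0,\rho}.$$

We need four standard inequalities. Taylor's formula gives, in any spatial norm,
$$\sup_t\|u_t\|\le\tau\sup_t\|u_{tt}\|+2\tau^{-1}\sup_t\|u\|,\qquad 0<\tau\le\tfrac12. \tag{4.2}$$
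Extend $u$ to $\mathbb R^n$ and apply (4.2) to its piece of frequency $2^j$, with $\tau=2^{-1-j/2}$. This gives
$$|u_t|_{\beta+1/2,\rho}\le C\|U\|_\rho\qquad(\beta\ne\tfrac12). \tag{4.3}$$
Let $D_h$ be a difference quotient of step $h$ in a coordinate $y_\alpha$, $\alpha<n$, with $D_0=\partial_\alpha$. Comparing $D_hg$ with its mean over a segment of length $\ell\le1$ gives
$$|D_hg|_{0,\rho}\le\ell^\beta|D_hg|_{\beta,\rho}+\ell^{\beta-1}|g|_{\beta,\rho+|h|}. \tag{4.4}$$
Finally, let $\Delta q=\operatorname{div}g+g'$ in $Q_\rho$, with $q=0$ on $y_n=0$. The local Schauder estimates [GT, Theorem 8.32, Corollary 8.36], rescaled to balls of radius comparable to $\delta$, give
$$\|q\|_{C^{1+\beta}(Q_{\rho-\delta})}\le C\big([g]_\beta+\sup|g'|+\delta^{-1-\beta}\sup|q|\big). \tag{4.5}$$

**Lemma 11.** Let $1\le\rho-\delta<\rho\le2-|h|$. Suppose $U=D_hV$ solves (S), with $\|U\|_\rho$ and $\|V\|_{\rho+|h|}$ finite. For every $\theta\in(0,1)$,
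$$\|U\|_{\rho-\delta}\le C\langle f\rangle_\rho+\theta\|U\|_\rho+C_\theta\big(\delta^{-2}\|V\|_{\rho+|h|}+\delta^{-3}|V|_{\beta,\rho+|h|}\big),$$
where $C$ depends only on $n$ and $\beta$.

*Proof.* First let $u$ be any vector field of the above regularity with compact support in $\{t\ge0,\ y_n\le0\}$. Let $w=u|_{y_n=0}$. We claim that
$$[\nabla u]_\beta\le C\mathcal R,\qquad \mathcal R=[\nabla u(0)]_\beta+[\operatorname{div}u]_\beta+[\operatorname{curl}u]_\beta+\sum_{\alpha<n}[w^\alpha_{tt}-\partial_\alpha w^n]_\beta. \tag{4.6}$$

Let $\bar w=e^{y_n|\nabla'|}w$ be the Poisson extension, so that $[\nabla\bar w]_\beta\le C[\nabla'w]_\beta$. The difference $u-\bar w$ is bounded and vanishes on $y_n=0$. It satisfies $\Delta(u-\bar w)^c=\partial_c\operatorname{div}u+\partial_b(\operatorname{curl}u)_{bc}$. Rescaling (4.5) to arbitrarily large cubes gives $[\nabla(u-\bar w)]_\beta\le C\mathcal R$.

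On $y_n=0$ we have, for $\alpha<n$,
$$\partial_\alpha w^n-|\nabla'|w^\alpha=(\operatorname{curl}u)_{\alpha n}+\partial_n(u-\bar w)^\alpha. \tag{4.7}$$
Hence $g=w^\alpha_{tt}-|\nabla'|w^\alpha$ satisfies $[g]_\beta\le C\mathcal R$. Take the Fourier transform in $y'$, and let $\kappa$ be the symbol of $|\nabla'|^{1/2}$. Since $w$ vanishes for large $t$,
$$\hat w^\alpha(t)=e^{-t\kappa}\hat w^\alpha(0)-\int_0^\infty\frac{e^{-|t-t'|\kappa}-e^{-(t+t')\kappa}}{2\kappa}\,\hat g(t')\,dt' .$$
This formula does not involve $w_t(0)$.

Let $\dot P_j$, $j\in\mathbb Z$, be homogeneous Littlewood–Paley projections. By scaling, $e^{-\tau|\nabla'|^{1/2}}$ has $L^\infty$ operator norm at most $Ce^{-c\tau2^{j/2}}$ at frequency $2^j$. Therefore
$$\|\dot P_jw^\alpha\|_\infty\le C\|\dot P_jw^\alpha(0)\|_\infty+C2^{-j}\|\dot P_jg\|_\infty\le C2^{-j(1+\beta)}\mathcal R .$$
This bounds $[\nabla'w^\alpha]_\beta$ and $[\,|\nabla'|w^\alpha]_\beta$. By (4.7) it also bounds $[\nabla'w^n]_\beta$, and (4.6) follows.

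Now let $U$ be as in the lemma. Choose a cutoff $\chi$ equal to 1 on $[0,\rho-\delta/2]\times Q_{\rho-\delta/2}$, with $|\partial^j\chi|\le C\delta^{-j}$. Let it vanish near $t=\rho$ and near all faces of $Q_\rho$ except $y_n=0$.

Apply (4.6) to $\chi u$. Note that $|f_1|+|f_2|\le C|\nabla u|$, and that $f_3^\alpha=u^\alpha_{tt}-\partial_\alpha u^n$ on $y_n=0$. This bounds $|u|_{1+\beta,\rho-\delta/2}$. Next apply (4.5) on $Q_{\rho-\delta/2}$ to
$$\Delta q=\operatorname{div}(\nabla u^n+f_3-f_4)-f_5 .$$
Then read off $u_{tt}$ from (S). With $|g|_*=|g|_{\beta,\rho}+\delta^{-\beta}|g|_{0,\rho}$, the result is
$$\|U\|_{\rho-\delta}\le C\big(\langle f\rangle_\rho+\delta^{-\beta}|(\nabla u,u_{tt})|_{0,\rho}+\delta^{-1}|u_t|_*+\delta^{-2}|U|_*\big).$$

Let $\theta'>0$ be small. By (4.2), $\delta^{-1}|u_t|_*\le\theta'|u_{tt}|_*+C_{\theta'}\delta^{-2}|u|_*$. By (4.4), with $\ell=\theta'\delta$ and $\ell=\delta$ respectively,
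$$\delta^{-\beta}|(\nabla u,u_{tt})|_{0,\rho}\le C\theta'^\beta\|U\|_\rho+C_{\theta'}\delta^{-1}\|V\|_{\rho+|h|},$$
$$|U|_*\le C\|V\|_{\rho+|h|}+\delta^{-1}|V|_{\beta,\rho+|h|}.$$
Choosing $\theta'$ small in terms of $\theta$ completes the proof. ∎

### 4.2 Proof of Proposition 10

We may assume $\gamma<1/2$. After rescaling time, we may assume $a_0(0)=-1$. Then $\nabla p(0,0)=e_n$ and $x_{tt}(0,0)=-e_n$.

**Step 1: rescaling.** The equations are invariant under
$$x^\epsilon=\epsilon^{-2}\big(x(\epsilon t,\epsilon^2y)-\epsilon t\,x_t(0,0)\big),\qquad p^\epsilon=\epsilon^{-2}p(\epsilon t,\epsilon^2y).$$
Write $x^\epsilon=y-\frac12t^2e_n+u$ and $p^\epsilon=y_n+q$. From now on $\mathsf C$ and $\omega$ refer to $x^\epsilon$. By (E) and (1.1), $U=(u,q)$ solves (S) with $f_0=\epsilon^{-2}\eta(\epsilon^2y')e_n$ and
$$\begin{aligned}f_1&=1+\operatorname{div}u-\det(I+\nabla u),\\ (f_2)_{bc}&=(\operatorname{curl}f_0+t\omega)_{bc}-\int_0^t(\partial_bu_t\cdot\partial_cu-\partial_cu_t\cdot\partial_bu)\,dt',\\ (f_3)_b&=-u_{tt}\cdot\partial_bu,\qquad f_4^b=-(\mathsf C^b_i-\delta^b_i)u^i_{tt},\qquad f_5=-\partial_t\mathsf C^b_i\,\partial_bu^i_t .\end{aligned}$$
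Thus
$$f=f^{\rm data}+\sum_{j=2}^n\mathcal N_j(U,\dots,U). \tag{4.8}$$
Here $\mathcal N_j$ is $j$-linear, independent of $\epsilon$, and commutes with translations in $y'$. By (4.1), $\langle D^kf^{\rm data}\rangle_2\le A^{k+1}M_k$ with a new constant $A$.

Suppose $x$ and $p$ are bounded in $C^{1+\beta}$ near the origin. As $\epsilon\to0$, the functions $\nabla u,\nabla q,u_{tt}$ tend to zero uniformly, and their $\beta$-seminorms are $O(\epsilon^{2\beta})$. Also $u,u_t,q$ vanish at the origin, and $|\nabla u_t|_{\gamma,2}=O(\epsilon)$. So, for any prescribed $\epsilon_0>0$, we can arrange
$$\|U\|_2+|\nabla u_t|_{\gamma,2}\le\epsilon_0. \tag{4.9}$$

**Step 2: one tangential derivative.** Take $\beta=\gamma$. We claim that $D_hU$ solves (S) with a right side $\tilde f$ satisfying
$$\langle\tilde f\rangle_\rho\le C\epsilon_0\|D_hU\|_\rho+C',$$
with $C'$ independent of $h$. For $f_0,f_1,f_3,f_4$ this follows from the product rule.

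In $D_hf_2$, integrate by parts in time the terms containing $\nabla D_hu_t$. This leaves products of $\nabla D_hu$ with translates of $\nabla u$ or $\nabla u_t$, and (4.9) applies.

The function $f_5$ is a sum of determinants with two rows $\nabla u^i_t$ and remaining rows $\nabla(x^\epsilon)^l$. So $D_hf_5$ is a sum of determinants of gradients. In each, one row is $\nabla\phi$ with $\phi=D_hu^i$ or $D_hu^i_t$, and another row is a translate of some $\nabla u^l_t$. Such a determinant is the divergence of $\phi$ times its cofactor vector. By (4.2), we may therefore move $D_hf_5$ into $\tilde f_4$, with the claimed bound.

Fix $\rho_1<2$. For small $\epsilon_0$ and $\theta$, Lemma 11 now gives
$$\|D_hU\|_{\rho-\delta}\le\tfrac12\|D_hU\|_\rho+C'\delta^{-3}\qquad(\rho\le\rho_1),$$
uniformly for small $h\neq0$. Iterate with steps $\delta_i$ proportional to $(9/10)^i$. The resulting series converges, since $(10/9)^3<2$. So $\|D_hU\|_\rho$ is bounded uniformly in $h$ for each $\rho<\rho_1$.

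Letting $h\to0$ gives $\|DU\|_\rho<\infty$ for all $\rho<2$. The new derivatives are continuous in $(t,y)$, because their Hölder bounds make the difference quotients converge uniformly.

**Step 3: raising the Hölder exponent.** Put $\beta=\gamma+1/2$ and write $x$ for $x^\epsilon$. By Step 2 and (4.3), $Dx$ and $Dx_t$ are bounded in $C^\beta$ on $[0,1]\times Q_1$.

Let $z_\alpha=\partial_nx\cdot\partial_\alpha x$ for $\alpha<n$. These relations and $\det\nabla x=1$ form a linear system for $\partial_nx$, with matrix close to the identity. So $\partial_nx$ is an affine function of $z$ with coefficients bounded in $C^\beta$. By (1.1),
$$\partial_tz_\alpha=\omega_{n\alpha}+2\,\partial_\alpha x_t\cdot\partial_nx .$$
This is a linear ODE for $z$ whose coefficients and data are bounded in $C^\beta$. Gronwall's inequality, applied to $z(t,y)-z(t,\tilde y)$, bounds $z$ in $C^\beta$. Hence $\nabla x$ is bounded in $C^\beta$.

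By (1.1) again, $\partial_b(\mathsf C^b_i\mathsf C^c_i\partial_cp)=\partial_t\mathsf C^b_i\partial_bx^i_t$ is bounded. So $p$ is locally bounded in $C^{1+\beta}$ [GT, Corollary 8.36]. After decreasing $\epsilon$, we may therefore assume (4.9) with this $\beta>1/2$.

**Step 4: all tangential derivatives.** Now (4.3) gives $|\nabla u_t|_{0,\rho}\le C\|U\|_\rho$. It follows that
$$\langle\mathcal N_j(U_1,\dots,U_j)\rangle_\rho\le C\prod_i\|U_i\|_\rho. \tag{4.10}$$
Only the terms $\int_0^tg_t\tilde g$ in $f_2$ need comment. Take the difference at two points of space and integrate by parts in time. This gives
$$\Big[\int_0^tg_t\tilde g\Big]_\beta\le C[g]_\beta\big(\sup|\tilde g|+\sup|\tilde g_t|\big)+C\sup|g_t|\,[\tilde g]_\beta ,$$
as required.

Suppose $\|D^iU\|_\rho<\infty$ for all $i\le k$ and $\rho<2$. Apply $D_hD^k$ to (4.8). The terms in which all derivatives fall on one factor are bounded by $C\epsilon_0\|D_hD^kU\|_\rho$, with $C$ independent of $k$. The other terms are bounded uniformly in $h$. The argument of Step 2 gives $\|D^{k+1}U\|_\rho<\infty$ for $\rho<2$. By induction this holds for all $k$.

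**Step 5: growth of the derivatives.** We use the classical method of nested domains. Put
$$S_k=\sup_{1\le\rho<3/2}(3/2-\rho)^{2k}\|D^kU\|_\rho<\infty .$$
For $k\ge2$, apply Lemma 11 with $h=0$ and $V=D^{k-1}U$, between the radii $\rho$ and $\rho+\delta$, where $\delta=(3/2-\rho)/k$. The weights at these two radii differ by a factor at most $(1-1/k)^{-2k}\le16$. Also $|D^{k-1}U|_{\beta,\rho}\le C\|D^{k-2}U\|_\rho$.

Use (4.10), and absorb the terms $C(\theta+\epsilon_0)S_k$ on the left. We obtain
$$S_k\le CA^{k+1}M_k+C\sum_{j=2}^n\ \sum_{\substack{k_1+\dots+k_j=k\\ k_i<k}}\frac{k!}{k_1!\cdots k_j!}\prod_iS_{k_i}+C(k^2S_{k-1}+k^4S_{k-2}),$$
with $C$ independent of $k$ and $\epsilon_0$.

We claim that $S_k\le\epsilon_0B^kM_k/(k+1)^2$. For large $B$ this holds for $k=0,1$. If it holds below $k$, then (1.2) gives
$$S_k\le\frac{\epsilon_0B^kM_k}{(k+1)^2}\cdot C\Big(\frac{A^{k+1}(k+1)^2}{\epsilon_0B^k}+\epsilon_0+\frac1B\Big).$$
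Choose $\epsilon_0$ small and then $B$ large. The second factor is then at most 1 for all $k\ge2$, which proves the claim.

By (4.2), $|D^ku_t|_{0,1}\le C4^kS_k$. Evaluating at $t=0$ and undoing the scaling proves the first assertion.

**Step 6: the linearized equation.** Let $U'=c\,\epsilon^{-2}(\xi,\pi)(\epsilon t,\epsilon^2y)$, with $c>0$ so small that $\|U'\|_2\le\epsilon_0$. Linearizing the computations of (1.1) and Step 1 shows that $U'$ solves (S) with right side
$$\partial_\tau\sum_j\mathcal N_j(U+\tau U',\dots,U+\tau U')\Big|_{\tau=0}.$$
There is no data term, because $\xi(0)=0$ and $\operatorname{curl}\nabla h=0$. So the pair $(U,U')$ is a small solution of two copies of (S), with a right side satisfying (4.8) and (4.10). Steps 4 and 5 used nothing else, so they apply to this pair. ∎

## 5. Proofs of Theorem 3 and Corollary 4

We use Gevrey regularity for the Dirichlet problem [LM, Chapter 8, §1]: if $s>1$ and $\Gamma$, $\Delta h$ and $h|_\Gamma$ are of class $G^s$, then $h\in G^s(\overline\Omega)$.

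*Proof of Theorem 3.* Use the coordinates of §4. Choose $\mu_k$ recursively, so large that $M_k$ is admissible, (4.1) holds, and $|D^k(v_0\circ\psi)|\le A^{k+1}M_k$ near $0$. In the $G^2$ case take $M_k=k!^2$.

Choose $\phi\in C^\infty(\mathbb R)$ such that the bounds
$$|\phi^{(k+1)}(0)|\le B^{k+1}M_k\qquad(k\ge0) \tag{5.1}$$
hold for no $B$. In general, Borel's lemma provides $\phi$ with $\phi^{(k+1)}(0)=k!M_k$. In the $G^2$ case take
$$\phi(y_1)=\sum_{j\ge2}e^{-j/\log j}\cos(j^2y_1).$$
This function belongs to $G^s$ for every $s>2$. It violates (5.1), because $|\phi^{(2k)}(0)|\ge(Lk)^{4k}e^{-Lk/\log(Lk)}$ for every integer $L\ge2$.

Let $h$ be harmonic in $\Omega$ with $h=\phi(y_1)$ on $\Gamma$. It has the stated regularity.

For small $\varepsilon$, the field $v_0+\varepsilon\nabla h$ is divergence free, has the same vorticity as $v_0$, and has negative Taylor coefficient at $y_0$. Suppose it has a classical solution, with $\varepsilon\ne0$. By Proposition 10 and the choice of $M_k$, we get $|D^k((\nabla h)\circ\psi)|\le B^{k+1}M_k$ near $0$ for some $B$. A solution in (b) would give the same bounds.

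On $y_n=0$ we have $\phi'(y_1)=((\nabla h)\circ\psi)\cdot\partial_1\psi$. The Leibniz rule and (4.1) now give (5.1), a contradiction. ∎

**Remark.** For each $\sigma>n/2+1$, data with no solution are dense among the $H^\sigma$ states of [IPTT] whose Taylor coefficient is negative somewhere. To see this, approximate the domain from inside by smooth domains and mollify the velocity. The Taylor coefficient remains negative somewhere, by Schauder estimates, so Theorem 3 applies.

*Proof of Corollary 4.* (a) If $\min a_0>0$, Lindblad's theorem applies on a short interval. If $\min a_0=0$, use Proposition 7. If $\min a_0<0$, use Theorem 3(b).

(b) If $a\ge0$, then (H) holds, and the proof of Theorem 1 applies from any initial time. Otherwise $a(t_0,y_0)<0$ for some $t_0<T$. Relabel by $x(t_0)$ and apply Theorem 3(b).

(c) If $v_0\in G^2(\overline\Omega)$, use Theorem 2(a). Conversely, suppose a classical solution exists. Proposition 10 with $M_k=k!^2$, applied at every boundary point, gives $v_0|_\Gamma\in G^2$. Also $\Delta v_0^c=\partial_b(\operatorname{curl}v_0)_{bc}\in G^2(\overline\Omega)$. Hence $v_0\in G^2(\overline\Omega)$. ∎
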